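\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Lg}{\mathsf{L}}

\title{Relaxation to the ground state\\ for conservative nonlinear Schr\"odinger equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Statistical arguments predict that a non-integrable nonlinear Schr\"odinger equation on a bounded domain drives a wave towards the ground state of the same mass, while the surplus of energy escapes to arbitrarily small scales. Growth of high Sobolev norms, which is now known in several cases, does not imply this behavior. This paper constructs solutions that exhibit it, on the circle and on every energy level above the minimal one, for the nonlinearity $(|\psi|^2-1)^p\psi$ with $p$ even and large. The proof is a rotating wave approximation for an infinite chain of resonances. It is valid for all positive times and gives the rate of the cascade.
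\end{abstract}

\section{Introduction}

\subsection{Long time behavior of confined waves}

A wave $\psi$ on the circle $\T=\R/2\pi\Z$, in a medium whose response depends on the local intensity, obeys the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
\ii\frac{\partial\psi}{\partial t}=-\frac{\partial^2\psi}{\partial x^2}+f(|\psi|^2)\psi ,
\end{equation}
where $f$ is a real function. Let $F$ be a primitive of $f$ and let $\langle\cdot\rangle$ be the mean value on $\T$. Solutions in $H^1$ conserve the mass and the energy
$$
\mathcal M(\psi)=\langle|\psi|^2\rangle,\qquad
\mathcal E(\psi)=\langle|\partial_x\psi|^2+F(|\psi|^2)\rangle .
$$
A \emph{ground state} is a minimizer of the energy among the functions of a given mass.

Can a solution whose energy is not minimal converge to a ground state? On the line, the surplus of energy can be radiated to spatial infinity. On the circle, all of it has to move to infinite frequency and never come back, although the equation is autonomous, Hamiltonian and reversible.

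Physicists expect this to be the usual fate of the solutions when the equation is not integrable. The prediction is known as \emph{soliton turbulence}, see Zakharov, Pushkarev, Shvets \& Yan'kov \cite{ZPSY} and Jordan \& Josserand \cite{JJ}. When the ground state is constant it is called \emph{wave condensation}, see Connaughton, Josserand, Picozzi, Pomeau \& Rica \cite{CJPPR}. Chatterjee \cite{Chatterjee} proved a statistical version, for microcanonical measures of discretized equations in a joint continuum and infinite volume limit. Biasi \& G\'erard \cite{BG} found explicit condensing solutions of some solvable resonant systems. As far as we know, no solution of an equation of type \eqref{eq:nls} on a compact manifold has been shown to relax to a ground state from a higher energy level. For the integrable equation $f(r)=r$ there is none, since its solutions are almost periodic (Gr\'ebert \& Kappeler \cite{GK}).

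\subsection{Averaging techniques and energy cascades}

The transfer of energy to small scales is usually measured by the $H^s$ norms with $s>1$, following Bourgain \cite{Bourgain}. Arbitrarily large finite growth on $\T^2$ was obtained by Colliander, Keel, Staffilani, Takaoka \& Tao \cite{CKSTT}, and by Guardia, Haus \& Procesi \cite{GHP} for analytic nonlinearities. Unbounded orbits of the cubic equation were constructed by Hani, Pausader, Tzvetkov \& Visciglia \cite{HPTV} on $\R\times\T^2$, and very recently by Chen \cite{ChenNLS} on $\T^2$. Chen \cite{ChenHW} also constructed infinite cascades for the half-wave equation on the circle, which has no dispersion.

Relaxation is a different requirement. A vanishing amount of energy is enough to make an $H^s$ norm large, so an orbit may be unbounded in $H^s$ and still be recurrent and precompact in $H^1$. Here a fixed amount of energy must cross every scale and leave nothing behind.

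Our construction resembles the mechanism studied by Chambrion \cite{Chambrion} for bilinear quantum systems. A weak potential oscillating at the difference of two eigenvalues transfers the population from one level to the other. Averaging justifies this in infinite dimension, and the levels that are not meant to take part are handled with unitarity and commutator estimates.

Equation \eqref{eq:nls} has no control, and the analogue of the periodic excitation comes from the potential $f(|\psi|^2)$. We store it in the initial datum. To each transition of a ladder of frequencies $k_n$ of size $2^n$ we attach $p-10$ auxiliary modes of much lower frequency, where $p$ is the order at which $f$ is flat. They are tuned so that the potential has a component with wave number $k_n-k_{n-1}$ and angular frequency $k_n^2-k_{n-1}^2$. Their amplitudes are chosen so that the transition consumes them entirely.

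Several ingredients are borrowed. The reduction to a set of frequencies without unwanted resonances follows \cite{CKSTT}. The elimination of the zero mode is that of Faou, Gauckler \& Lubich \cite{FGL}. The reduced system resembles the dyadic model of Katz \& Pavlovi\'c \cite{KP}. The integration of the error from $t=+\infty$ is a classical device, also used in \cite{ChenHW}.

\subsection{Framework and notation}

A function $v$ on $\T$ is identified with the sequence $(v_k)_{k\in\Z}$ of its Fourier coefficients. We set $\|v\|_{\dot H^\sigma}^2=\sum|k|^{2\sigma}|v_k|^2$ and $\Pi v=v-\langle v\rangle$. The free propagator $U_t$ multiplies $v_k$ by $\ee^{-\ii k^2t}$.

\begin{assumption}\label{ass}
The function $f:[0,\infty)\to\R$, the number $\rho>0$ and the integer $p$ are such that
\begin{enumerate}
\item $f$ is smooth, and real analytic near $\rho$;
\item $p$ is even;
\item $f'(\rho)=\dots=f^{(p-1)}(\rho)=0$ and $f^{(p)}(\rho)\neq0$.
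\end{enumerate}
\end{assumption}

Throughout the paper $m=p-10$ and $q=p-1$. For $\tau\ge0$ we set
$$
\eps=\eps(\tau)=(1+\tau)^{-1/q},\qquad \beta_n=\min(2^{-n},\eps),\qquad \Lg=1+\log(1+\tau).
$$
For $\alpha>0$ one has $\int_\tau^\infty\eps^{q+\alpha}=\frac q\alpha\eps^\alpha$ and $\int_0^\tau\eps^{q-\alpha}\le\frac q\alpha\eps^{-\alpha}$. The corresponding upper bounds hold, with other constants, when a power of $\Lg$ is inserted on both sides.

\subsection{Main result}

\begin{theorem}\label{thm}
There exists $p_0$ with the following property. Let $(f,\rho,p)$ satisfy Assumption~\ref{ass} with $p\ge p_0$, and let $1<s<2$. For every $e>0$, equation \eqref{eq:nls} has a solution $\psi\in C([0,\infty),H^s(\T))$ with mass $\rho$ and energy $F(\rho)+e$ such that, for large $t$,
\begin{equation}\label{eq:conv}
\big\|\psi(t)-\sqrt\rho\,\ee^{-\ii f(\rho)t}\big\|_{L^\infty}\le C\,t^{-\frac1{p-1}}(\log t)^p .
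\end{equation}
For every $\sigma\in(0,s]$ there is $C_\sigma$ such that, for large $t$,
\begin{equation}\label{eq:rate}
C_\sigma^{-1}\,t^{\frac{\sigma-1}{p-1}}\le\|\psi(t)\|_{\dot H^\sigma}\le C_\sigma\,t^{\frac{\sigma-1}{p-1}} .
\end{equation}
Moreover $\|\psi(0)-\sqrt\rho\|_{H^s}=O(\sqrt e)$ as $e$ tends to $0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $p\ge p_0$ be even and $d\ge1$. For the equation
$$
\ii\partial_t\psi=-\Delta\psi+(|\psi|^2-1)^p\psi\qquad\text{on }\T^d,
$$
the ground states of mass $1$ are the constants of modulus $1$. Every higher energy level contains a solution of mass $1$ that converges to the ground state $1$, uniformly and weakly in $H^1$, as $t\to+\infty$. This solution is bounded in $H^1$, and its $\omega$-limit set in $H^1$ is empty.
\end{corollary}

\begin{remark}
Theorem~\ref{thm} shows that relaxation occurs. It does not show that relaxation is typical. Assumption~\ref{ass} excludes the cubic equation and singles out the mass $\rho$. The value of $p_0$ given by the proof is very large, and we have not tried to reduce it.
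\end{remark}

\subsection{Content of this paper}

Section~\ref{sec:freq} is arithmetic and selects the frequencies. Section~\ref{sec:avg} studies the averaged system on these frequencies: it has a solution that tends to zero, and the linearization along this solution can be inverted. Section~\ref{sec:inf} takes the other frequencies and the non-resonant terms into account, and proves Theorem~\ref{thm}. Corollary~\ref{cor} is proved in Section~\ref{sec:ex}.

\section{Choice of the frequencies}\label{sec:freq}

\subsection{Arithmetic framework}

Let $\mathcal I$ consist of the integers $n\ge-1$ and of the pairs $(n,j)$ with $n\ge1$ and $1\le j\le m$. In both cases $n$ is called the \emph{level} of the index. We look for integers $(\nu_i)_{i\in\mathcal I}$, written $\nu_n=k_n$ and $\nu_{(n,j)}=h_{n,j}$, and we denote their set by $\Lambda$. For a finitely supported $\ell\in\Z^{\mathcal I}$, let
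$$
|\ell|=\sum_i|\ell_i|,\qquad A(\ell)=\sum_i\ell_i\nu_i,\qquad B(\ell)=\sum_i\ell_i\nu_i^2 .
$$
With $(\be_i)$ the canonical basis, the resonances that we want are
$$
R_n=2\be_{n-1}+8\be_{n-2}+\sum_{j=1}^m\be_{(n,j)}-\be_n\qquad(n\ge1).
$$
Note that $|R_n|=p+1$. The coefficients $2$ and $8$ are chosen because the roots of $x^2-2x-8$ are $-2$ and $(-2)^2$.

\begin{proposition}\label{pro:freq}
Let $m\ge16$ and $1/2<\gamma\le3/4$. There exist distinct nonzero integers $(\nu_i)_{i\in\mathcal I}$ such that
\begin{enumerate}
\item[(i)] $A(R_n)=B(R_n)=0$ for every $n\geq 1$;
\item[(ii)] $C^{-1}2^n\le|k_n|\le C2^n$ and $2^{n/4}\le|h_{n,j}|\le C2^{\gamma n}$;
\item[(iii)] if $|\ell|\le p+1$ and $A(\ell)=B(\ell)=0$, then $\ell=0$ or $\ell=\pm R_n$ for some $n$;
\item[(iv)] if $|\ell|\le p+1$ and two integers $k,k'$ satisfy $k+k'=A(\ell)$ and $k^2+k'^2=B(\ell)$, then $k$ and $k'$ belong to $\Lambda\cup\{0\}$.
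\end{enumerate}
\end{proposition}

In this section the constants may depend on $p$ and $\gamma$. We use three classical facts, for which we refer to \cite{Siegel} and \cite{IK}.
\begin{itemize}
\item \emph{Gauss--Siegel bound.} For every $\delta>0$, a positive integer $Q\equiv3\pmod 8$ has at least $c_\delta Q^{1/2-\delta}$ representations as a sum of three squares.
\item \emph{Divisor bound.} For every $\delta>0$, the equation $3x^2+y^2=Q$ has at most $C_\delta(1+|Q|)^\delta$ integer solutions.
\item \emph{Large sieve.} Let $\mathcal P$ be a nonempty set of primes $\varpi\le\sqrt L$. If a set of integers lies in an interval of length $L$ and omits at least $\varpi/3$ classes modulo each $\varpi\in\mathcal P$, then it has at most $CL/\#\mathcal P$ elements.
\end{itemize}

\subsection{Adding one frequency}

\begin{definition}
A vector $\ell$ is \emph{admissible} if $|\ell|\le(p+1)^2$ and if, for each $n\geq 1$, at least three of the entries $\ell_{(n,j)}$ vanish. It is \emph{good} if the two following conditions hold.
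\begin{enumerate}
\item[(a)] If $A(\ell)^2=jB(\ell)$ for an integer $j$ with $|j|\le(p+1)^2+2$, then $\ell=0$ or $\ell=j\be_i$ for some $i$.
\item[(b)] If $2B(\ell)-A(\ell)^2$ is the square of an integer, then $\ell$ has nonnegative entries and $|\ell|\le2$.
\end{enumerate}
\end{definition}

Goodness depends only on the frequencies indexed by the support of $\ell$. The zero vector is good.

\begin{lemma}\label{lem:one}
Let $\ell=\ell'+c\be_i$ with $c\ne0$, $\ell'_i=0$ and $|\ell|\le(p+1)^2$, and let $L\ge2$. Assume that the frequencies on the support of $\ell'$ are fixed, have modulus at most $(2L)^{1/(2\gamma-1)}$, and make $\ell'$ good. Then $\ell$ is good for all but $CL^{2/3}$ of the integers $\nu_i$ in any interval of length $L$.
\end{lemma}

\begin{proof}
Write $x=\nu_i$, $A'=A(\ell')$ and $B'=B(\ell')$. Then
$$
A(\ell)^2-jB(\ell)=c(c-j)x^2+2cA'x+A'^2-jB'.
$$
If this polynomial vanishes identically, then $j=c$ and $A'=0$. Condition (a) for $\ell'$, with the integer $0$, then gives $\ell'=0$, so that $\ell=j\be_i$. Otherwise the polynomial has at most two roots. Hence (a) fails for a bounded number of $x$.

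Next, $2B(\ell)-A(\ell)^2$ is the polynomial
$$
P(x)=c(2-c)x^2-2cA'x+2B'-A'^2,\quad\text{with discriminant}\quad \Delta=8c\big(A'^2-(2-c)B'\big).
$$
Suppose that $\Delta=0$. By (a), $\ell'=0$ or $\ell'=(2-c)\be_{i'}$, and $P(x)=c(2-c)(x-x_0)^2$ with $x_0=0$ or $x_0=\nu_{i'}$. If $c\in\{1,2\}$, the conclusion of (b) holds. For the other values of $c$, $P$ is negative except at $x_0$.

Suppose that $\Delta\ne0$, and let $\varpi\ge11$ be a prime that does not divide $\Delta$. Modulo $\varpi$, the polynomial $P$ has degree one, or has degree two and no double root. The sum of the Legendre symbols of its values is therefore $0$ or $\pm1$. Thus $P(x)$ is a non-residue for at least $(\varpi-3)/2\ge\varpi/3$ classes $x$. Since $\Delta$ has $O(\log L)$ prime factors, the large sieve shows that $P(x)$ is a square for $O(\sqrt L\log L)$ values of $x$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:freq}}

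Let $n_0$ be a large integer, and set $Z_n=2^{n+n_0}$, $L_n=Z_n^{2\gamma-1}$ and $H_n=Z_n^\gamma$. Until $n_0$ is fixed, the constants do not depend on it. We take
$$
k_n=(-1)^n(Z_n-g_n),\qquad L_n\le g_n\le\tfrac32L_n .
$$
Property (i) means that $h_n=(h_{n,j})_j$ belongs to
$$
\mathcal H_n=\Big\{h\in\Z^m:\ \sum h_j=\Sigma_n,\ \sum h_j^2=Q_n\Big\},
$$
where
\begin{align*}
\Sigma_n&=k_n-2k_{n-1}-8k_{n-2}=O(L_n),\\
Q_n&=k_n^2-2k_{n-1}^2-8k_{n-2}^2=2Z_n(g_{n-1}+2g_{n-2}-g_n)+O(L_n^2).
\end{align*}
Since $2\gamma-1\le1/2$, the last bracket lies between $L_n/5$ and $7L_n/2$. For $n_0$ large we thus have $H_n^2/3\le Q_n\le9H_n^2$ and $|\Sigma_n|\le H_n/10$. Also $Q_n\equiv\Sigma_n\pmod2$.

\emph{Counting.} There are at least $cH_n^{m-4}$ choices of $h_5,\dots,h_m$, of modulus at most $H_n/(10m)$, for which $\Sigma'=\Sigma_n-\sum_{j\ge5}h_j$ is odd. For such a choice $Q'=Q_n-\sum_{j\ge5}h_j^2$ is odd. The integer $4Q'-\Sigma'^2$ is at least $H_n^2$ and is congruent to $3$ modulo $8$. In each of its representations $x^2+y^2+z^2$ the three integers are odd, and half of these representations satisfy $\Sigma'+x+y+z\equiv0\pmod4$. For those, the numbers
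$$
\frac{\Sigma'+x+y+z}4,\quad\frac{\Sigma'+x-y-z}4,\quad\frac{\Sigma'-x+y-z}4,\quad\frac{\Sigma'-x-y+z}4
$$
are integers with sum $\Sigma'$ and sum of squares $Q'$. By the Gauss--Siegel bound, $\#\mathcal H_n\ge c_\delta H_n^{m-3-\delta}$ for every $\delta>0$.

If $m-3$ coordinates of a point of $\mathcal H_n$ are given, the other three, say $x,y,z$, have a given sum and a given sum of squares. This determines $3(x-y)^2+(x+y-2z)^2$, and leaves at most $C_\delta H_n^\delta$ possibilities. Consequently, for any $m-3$ coordinates and any $\Omega\subset\Z^{m-3}$, the proportion of the points of $\mathcal H_n$ for which these coordinates lie in $\Omega$ is at most
\begin{equation}\label{eq:prop}
C\,H_n^{1/6}\,H_n^{-(m-3)}\,\#\Omega .
\end{equation}

\emph{Induction.} We choose $k_{-1},k_0,k_1,h_1,k_2,h_2,\dots$ in this order, in such a way that every admissible vector supported on the indices already treated is good. At level $n$ there are at most $C(n+2)^{(p+1)^2}$ such vectors, and all frequencies have modulus at most $Z_n$. Replacing entries by $0$ preserves admissibility.

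By Lemma~\ref{lem:one}, each vector forbids at most $CL_n^{2/3}$ values of $k_n$. If $n_0$ is large, some value remains, whatever $n$.

To choose $h_n$, fix an admissible $\ell$ and three indices $(n,j)$ at which it vanishes. Apply Lemma~\ref{lem:one} to the other $m-3$ coordinates of $h_n$, one after the other, in the interval $[-3H_n,3H_n]$. We find that $\ell$ is good unless these coordinates lie in a set of at most $CH_n^{m-3-1/3}$ points. By \eqref{eq:prop}, $\ell$ forbids a proportion at most $CH_n^{-1/6}$ of $\mathcal H_n$. The same bound holds for the proportion of points with a coordinate of modulus less than $H_n^{1/2}$, and we discard these too. If $n_0$ is large, some point remains. We now fix $n_0$.

\emph{Verification.} Properties (i) and (ii) hold by construction. Condition (a) with $j=0$, applied to $\be_i$ and $\be_i-\be_{i'}$, shows that the frequencies are nonzero and distinct.

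Let $|\ell|\le p+1=m+11$. For each $n$, some value $c_n$ occurs at least three times among the $\ell_{(n,j)}$. Otherwise the sum of their moduli would be at least $4(1+2+3)+4(m-14)>m+11$. Since $3\sum|c_n|\le p+1$, the vector $\tilde\ell=\ell-\sum c_nR_n$ is admissible, hence good. It has the same $A$ and $B$ as $\ell$.

In case (iii), condition (a) gives $\tilde\ell=0$. Then $m\sum|c_n|\le|\ell|<2m$, which proves the claim. In case (iv), $2B-A^2=(k-k')^2$. By (b) there are $x,y\in\Lambda\cup\{0\}$ with $x+y=k+k'$ and $x^2+y^2=k^2+k'^2$. Hence $\{k,k'\}=\{x,y\}$. \qed

\section{Estimates for the averaged system}\label{sec:avg}

\subsection{The averaged vector field}\label{sec:field}

Given $s\in(1,2)$, we fix $\gamma\in(1/2,3/4]$ with $\gamma s<1$, and the set $\Lambda$ of Proposition~\ref{pro:freq}. For $v\in H^s$ with zero mean, define
$$
Y(t,v)=c_p\,U_{-t}\Pi\big(U_tv-\overline{U_tv}\big)^p,\qquad
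X(v)=\frac1{2\pi}\int_0^{2\pi}Y(t,v)\dd t,\qquad c_p=\frac{2!\,8!}{p!}.
$$
With the notation $v_l^{+}=v_l$ and $v_l^{-}=\bar v_l$, we have for $k\neq0$
\begin{equation}\label{eq:X}
X(v)_k=c_p\sum\prod_{j=1}^p\omega_jv_{l_j}^{\omega_j}.
\end{equation}
The sum runs over the signs $\omega_j$ and the nonzero integers $l_j$ such that $\sum\omega_jl_j=k$ and $\sum\omega_jl_j^2=k^2$.

Let $v$ be supported on $\Lambda$. By property (iv) with $k'=0$, so is $X(v)$. For $k\in\Lambda$, each term of \eqref{eq:X} gives a relation $A(\ell)=B(\ell)=0$ with $|\ell|$ odd and at most $p+1$. By (iii), $\ell=\pm R_n$. Counting the orderings of the factors, we obtain
$$
X(v)_k=\sum_{n\ge1}\Big(\mathbf 1_{k=k_n}M_n-v_{k_n}\overline{\partial M_n/\partial v_k}\Big),\qquad
M_n=v_{k_{n-1}}^2v_{k_{n-2}}^8\prod_{j=1}^mv_{h_{n,j}} .
$$

Consider the real sequences $\ba$, supported on $\Lambda$, with $\ba_{k_n}=a_n$ and $\ba_{h_{n,j}}=b_n$ for all $j$. We agree that $a_n=0$ for $n<-1$ and $b_n=0$ for $n\le0$. The equation $\dot\ba=X(\ba)$ then reads
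\begin{equation}\label{eq:chain}
\dot a_n=P_nb_n^m-d_na_n,\qquad \dot b_n=-r_nb_n,
\end{equation}
where
$$
P_n=a_{n-1}^2a_{n-2}^8,\qquad r_n=a_nP_nb_n^{m-2},\qquad
d_n=2a_{n+1}a_{n-1}^8b_{n+1}^m+8a_{n+2}a_{n+1}^2a_n^6b_{n+2}^m .
$$

By \eqref{eq:X}, the differential of $X$ at such a point has the form
\begin{equation}\label{eq:DX}
DX(\ba)\zeta=\mathsf J\zeta-\mathsf S\bar\zeta .
\end{equation}
The entries $\mathsf J_{kk'}$ and $\mathsf S_{kk'}$ are both given by $pc_p\sum\prod_{j=1}^q\omega_j\ba_{l_j}$. For $\mathsf J$, the sum is subject to $\sum\omega_jl_j=k-k'$ and $\sum\omega_jl_j^2=k^2-k'^2$. For $\mathsf S$, it is subject to $\sum\omega_jl_j=k+k'$ and $\sum\omega_jl_j^2=k^2+k'^2$. Thus $\mathsf S$ is real and symmetric. Since $q$ is odd, $\mathsf J$ is real and skew-symmetric. Property (iv) has two consequences:
\begin{equation}\label{eq:block}
\begin{array}{ll}
\mathsf J_{kk'}=\mathsf S_{kk'}=0&\text{if exactly one of $k,k'$ is in $\Lambda$},\\[2pt]
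\mathsf S_{kk'}=0&\text{if neither is in $\Lambda$}.
\end{array}
\end{equation}

In the rest of Section~\ref{sec:avg}, $c$ and $C$ are positive \emph{absolute} constants. Other constants carry a subscript.

\subsection{The cascade}

From now on, $\ba(\tau)$ is the solution of \eqref{eq:chain} with
$$
a_{-1}(0)=\sqrt2,\qquad a_0(0)=1,\qquad a_n(0)=0,\quad b_n(0)=2^{-n}\quad(n\ge1).
$$
It exists locally in $\ell^\infty$. The form of \eqref{eq:chain} shows that $b_n>0$ for $n\ge1$, and then that $a_n\ge0$. Hence $b_n$ is non-increasing. By differentiation one checks the identities
\begin{equation}\label{eq:MR}
a_n^2+b_n^2=2b_{n+1}^2+8b_{n+2}^2\qquad(n\ge-1),
\end{equation}
which hold at $\tau=0$. It follows that
\begin{equation}\label{eq:crude}
a_n^2+b_n^2\le4^{-n}\quad(n\ge-1),\qquad a_n\le C\tau2^{-np}\quad(n\ge1),
\end{equation}
and that the solution is defined for all $\tau\ge0$.

For $n\ge1$ let $T_n=m^{-1/4}2^{nq}$ and $T_n'=(3/2)^q2^{nq}$. For $n\le0$ let $T_n=T_n'=0$. Observe that $\beta_n=2^{-n}$ on $[0,T_n]$ when $n\geq 1$, and that $\beta_n\ge\eps/2$ on $[T_n,\infty)$ for every $n$.

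\begin{lemma}\label{lem:cascade}
Let $K\ge1$. If $m$ is large enough, then
\begin{enumerate}
\item[(i)] $0.9\,\beta_n\le b_n\le1.1\,\beta_n$ for $n\ge1$, and $a_n\le4\beta_n$ for $n\ge-1$;
\item[(ii)] $a_n\ge\beta_n/2$ for $n\ge-1$ and $\tau\ge T_n'$;
\item[(iii)] $a_n^2\ge K\beta_n^2/m$ for $n\ge-1$ and $\tau\ge T_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that some $b_n$ reaches $1.1\,\eps$. Since $b_n\le2^{-n}$, there is a first time $\tau_*$ at which this happens, and $\tau_*\ge1$. Let $\Gamma=b_n(\tau_*)=1.1\,\eps(\tau_*)$, so that $\Gamma^q\tau_*\ge1.1^q/2$. On $[\tau_*/2,\tau_*]$ we have $b_n\ge\Gamma$, and $b_j\le2^{1/q}\Gamma$ for all $j$. By \eqref{eq:MR},
$$
a_{n-1}^2\ge\Gamma^2/2,\qquad a_{n-2}^2\ge6\Gamma^2,\qquad a_j\le4\Gamma\ \text{ for all }j
$$
on this interval. Therefore $P_n\geq\Gamma^{10}$ and $\dot a_n\ge\Gamma^p-C\Gamma^qa_n$. On $[3\tau_*/4,\tau_*]$ this yields $a_n\ge c\Gamma$, and hence $-\dot b_n\ge c\Gamma^p$. We get $2\Gamma\ge b_n(3\tau_*/4)\ge c\,1.1^q\,\Gamma$, which is false for large $m$. This proves the upper bound on $b_n$. The bound on $a_n$ follows from \eqref{eq:MR}.

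Now $-\dot b_n\le C\eps^{11}b_n^{m-1}$ and $q-11=m-2$. By integration,
$$
b_n^{2-m}\le2^{n(m-2)}+Cq\,\eps^{2-m}\le Cq\,\beta_n^{2-m}.
$$
Since $(Cq)^{1/(m-2)}$ tends to $1$, the lower bound follows.

(ii) For $n\in\{-1,0\}$ we have $a_n^2\ge2b_1^2\ge\eps^2/4$. For $n\ge1$ and $\tau\ge T_n'$ we have $\beta_n=\eps$, $\beta_{n+1}\ge3\eps/4$ and $\beta_{n+2}\ge3\eps/8$. By \eqref{eq:MR} and (i), $a_n^2\ge(0.81\cdot\frac94-1.21)\eps^2\ge\eps^2/4$.

(iii) By (ii), we may assume that $n\ge1$ and $\tau\le T_n'$. The rates $d_n$, $r_{n+1}$ and $r_{n+2}$ are at most $C2^{-m}2^{-nq}$, so their integrals over $[0,T_n']$ are at most $C(3/4)^m$. For large $m$ and $0\le\tau'\le\tau\le T_n'$ we deduce
\begin{equation}\label{eq:early}
a_n(\tau)\ge\frac12\Big(a_n(\tau')+\int_{\tau'}^\tau P_nb_n^m\Big),\qquad
a_n^2+b_n^2\ge\Big(1-\frac1m\Big)4^{-n}.
\end{equation}
It is therefore enough to find one time in $[0,T_n]$ at which $a_n^2\ge4K4^{-n}/m$. Suppose that there is none. Then $b_n^m\ge(1-5K/m)^{m/2}2^{-nm}\ge\ee^{-5K}2^{-nm}$ on $[0,T_n]$. Since $T_{n-1}'\le T_n/2$, statement (ii) gives $P_n\ge c2^{-10n}$ on $[T_n/2,T_n]$. By \eqref{eq:early}, $a_n(T_n)\ge c\,\ee^{-5K}m^{-1/4}2^{-n}$. For large $m$ this is a contradiction.
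\end{proof}

\subsection{Linearization along the cascade}

By \eqref{eq:DX} and \eqref{eq:block}, the real perturbations supported on $\Lambda$ obey a closed system. With a forcing term $\Phi$, it reads
\begin{equation}\label{eq:real}
\dot\zeta=(\mathsf J-\mathsf S)\zeta+\Phi\qquad\text{in }\ell^\infty(\Lambda,\R).
\end{equation}
Its matrix couples only levels at distance at most $2$, and the entries in a row of level $n$ are bounded by $C_m\beta_n^q$. Let $\Upsilon(\tau_2,\tau_1)$ be its propagator.

\begin{proposition}\label{pro:real}
There exists $m_0$ such that the following holds for $m\ge m_0$.
\begin{enumerate}
\item[(i)] For $\tau_1\le\tau_2$, the norm of $\Upsilon(\tau_2,\tau_1)$ in $\ell^\infty$ is at most $C_m\,\eps(\tau_1)/\eps(\tau_2)$.
\item[(ii)] Let $1<\theta<2$. For every continuous $\Phi$ with $\|\Phi\|_{\ell^\infty}\le\eps^{\theta+q}$, equation \eqref{eq:real} has a solution on $[0,\infty)$, depending linearly on $\Phi$, with $\|\zeta\|_{\ell^\infty}\le C_{m,\theta}\,\eps^\theta$.
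\end{enumerate}
\end{proposition}

System \eqref{eq:real} commutes with the permutations of the auxiliary modes of each level, so it splits into two parts.

In the first part, the components $\zeta_{k_n}$ vanish and $\sum_j\zeta_{h_{n,j}}=0$. The equation is then $(b_n\zeta_{h_{n,j}})'=b_n\Phi_{h_{n,j}}$. Statement (i) follows from Lemma~\ref{lem:cascade}(i), and statement (ii) follows by integration from $+\infty$.

In the second part, $\zeta_{k_n}=\xi_n$ and $\zeta_{h_{n,j}}=\chi_n$ for all $j$, with $\chi_n=0$ for $n\le0$. The equation is the linearization of \eqref{eq:chain}. Writing $\delta$ for the differential in the direction $(\xi,\chi)$, it is
\begin{align}
\dot\xi_n&=mP_nb_n^{m-1}\chi_n+b_n^m\,\delta P_n-\delta(d_na_n)+\Phi^a_n,\label{eq:xi}\\
\dot\chi_n&=-P_nb_n^{m-1}\xi_n-(m-1)r_n\chi_n-a_nb_n^{m-1}\,\delta P_n+\Phi^b_n .\label{eq:chi}
\end{align}
The linearization of \eqref{eq:MR} leads to the quantities
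$$
D_n=a_n\xi_n+b_n\chi_n-2b_{n+1}\chi_{n+1}-8b_{n+2}\chi_{n+2},
$$
whose derivatives involve only the forcing:
\begin{equation}\label{eq:D}
\dot D_n=a_n\Phi^a_n+b_n\Phi^b_n-2b_{n+1}\Phi^b_{n+1}-8b_{n+2}\Phi^b_{n+2}.
\end{equation}
The next lemma says that, for large $m$, these quantities are the only obstruction to decay.

\begin{lemma}\label{lem:forward}
There exists $m_0$ such that the following holds for $m\ge m_0$ and $0\le\vartheta\le2$. Let $(\xi,\chi)$ solve \eqref{eq:xi}--\eqref{eq:chi} in $\ell^\infty$ on $I=[\tau_1,\tau_2]$, with bounded forcing. Assume that, for some $S$ and every $n$,
\begin{itemize}
\item $|\xi_n|$ and $|\chi_n|$ are at most $S\beta_n^\vartheta$ at time $\tau_1$;
\item $\int_{I\cap[0,T_n]}(|\Phi^a_n|+|\Phi^b_n|)\le S2^{-n\vartheta}$;
\item $|\Phi^b_n|\le S\beta_n^{\vartheta+q}$ and $|D_n|\le S\beta_n^{\vartheta+1}$ on $I\cap[T_n,\infty)$.
\end{itemize}
Then $|\xi_n|$ and $|\chi_n|$ are at most $C_mS\beta_n^\vartheta$ on $I$.
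\end{lemma}

\begin{proof}
Let
$$
\mathcal N=\sup_{n,\ \tau\in I}\beta_n^{-\vartheta}\max\big(|\chi_n|,m^{-1/2}|\xi_n|\big).
$$
This number is finite. Indeed, the matrix of the system is bounded for the supremum norm with weights $2^{n\vartheta}$, and so are the initial datum and the primitive of the forcing. We use Lemma~\ref{lem:cascade} with a constant $K$ to be chosen.

\emph{Before $T_n$.} Let $n\ge1$ and $y_n=(\chi_n^2+\xi_n^2/m)^{1/2}$. In the derivative of $y_n^2$, the first terms of \eqref{eq:xi} and \eqref{eq:chi} cancel, and the term with $r_n$ is nonpositive. By \eqref{eq:crude},
$$
b_n^m\le2^{-nm},\qquad a_nb_n^{m-1}\le m^{-1/2}(a_n^2+b_n^2)^{m/2}\le m^{-1/2}2^{-nm}.
$$
Moreover
$$
|\delta P_n|\le C\sqrt m\,2^{-n(9+\vartheta)}\mathcal N,\qquad
|\delta(d_na_n)|\le Cm^{3/2}2^{-m}2^{-n(q+\vartheta)}\mathcal N .
$$
Hence $\dot y_n\le C2^{-n(q+\vartheta)}\mathcal N+|\Phi^a_n|+|\Phi^b_n|$, and
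\begin{equation}\label{eq:A}
y_n\le\beta_n^\vartheta\big(Cm^{-1/4}\mathcal N+3S\big)\qquad\text{on }I\cap[0,T_n].
\end{equation}

\emph{After $T_n$.} The definition of $D_n$ gives $|a_n\xi_n|\le C\beta_n^{\vartheta+1}(\mathcal N+S)$. By Lemma~\ref{lem:cascade}(iii),
\begin{equation}\label{eq:B}
\frac{|\xi_n|}{\sqrt m}\le\frac C{\sqrt K}\beta_n^\vartheta(\mathcal N+S),\qquad
\frac{|\xi_n|}{a_n}\le\frac{Cm}K\beta_n^{\vartheta-1}(\mathcal N+S).
\end{equation}
For $n\ge1$, equation \eqref{eq:chi} shows that $u=\chi_nb_n^{-\vartheta}$ satisfies $\dot u=-r_n\big((m-1-\vartheta)u+\Theta\big)$, where
$$
\Theta=b_n^{1-\vartheta}\Big(\frac{\xi_n}{a_n}+2\frac{\xi_{n-1}}{a_{n-1}}+8\frac{\xi_{n-2}}{a_{n-2}}\Big)-\frac{\Phi^b_n}{r_nb_n^\vartheta}.
$$
Since $T_{n-2}\le T_{n-1}\le T_n$, estimate \eqref{eq:B} applies to the three levels involved, and $r_n\ge c_m\beta_n^q$. Using $\beta_n\le\beta_{n-1}\le\beta_{n-2}\le4\beta_n$, we get $|\Theta|\le CmK^{-1}\mathcal N+C_mS$. Therefore $|u|$ does not exceed the larger of $CK^{-1}\mathcal N+C_mS$ and of its value at time $\max(\tau_1,T_n)$. That value is controlled by the hypothesis or by \eqref{eq:A}.

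Altogether, $\mathcal N\le C(m^{-1/4}+K^{-1/2})\mathcal N+C_mS$. We choose $K$, and then $m_0$, so that the coefficient of $\mathcal N$ is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:real}]
Only the second part of the system remains to be treated.

(i) Without forcing, $D_n$ is constant, so $|D_n|\le C\eps(\tau_1)\|\zeta(\tau_1)\|_{\ell^\infty}$. On $[T_n,\tau_2]$ we have $\beta_n\ge\eps(\tau_2)/2$. Lemma~\ref{lem:forward} applies with $\vartheta=0$ and $S=C\|\zeta(\tau_1)\|_{\ell^\infty}\,\eps(\tau_1)/\eps(\tau_2)$.

(ii) In this paragraph $C$ may depend on $m$ and $\theta$. For $k\in\Lambda$ of level $n$, let $\zeta^1_k(\tau)=-\int_{\min(\tau,T_n)}^{T_n}\Phi_k$. Then $\|\zeta^1\|_{\ell^\infty}\le C\eps^\theta$. The difference $\zeta-\zeta^1$, whose components we now call $(\xi,\chi)$, must solve \eqref{eq:real} with the forcing
$$
\tilde\Phi_k=\mathbf 1_{\tau\ge T_n}\Phi_k+\big((\mathsf J-\mathsf S)\zeta^1\big)_k,\qquad|\tilde\Phi_k|\le C\beta_n^q\eps^\theta .
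$$
This forcing meets the requirements of Lemma~\ref{lem:forward} with $\vartheta=\theta$ and $S=C$. By \eqref{eq:D}, it also gives $\int_\tau^\infty|\dot D_n|\le C\beta_n(\tau)^{\theta+1}$.

We choose the initial datum so that every $D_n$ tends to zero at infinity. This prescribes numbers $D_n(0)$ of modulus at most $C2^{-n(\theta+1)}$. For $n\ge1$ we take $\xi_n(0)=0$ and $\chi_n(0)=2^nx_n$, where
$$
x_n=D_n(0)+2x_{n+1}+8x_{n+2}.
$$
Since $2^{-\theta}+2^{1-2\theta}<1$, this system has a unique solution with $|x_n|\le C2^{-n(\theta+1)}$. The values $D_0(0)$ and $D_{-1}(0)$ then determine $\xi_0(0)$ and $\xi_{-1}(0)$. All hypotheses of Lemma~\ref{lem:forward} now hold on every interval $[0,\tau_2]$, and the lemma gives the desired bound.
\end{proof}

\section{Infinite dimensional estimates}\label{sec:inf}

We set $p_0=10+\max(m_0,16)$ and fix an even $p\ge p_0$. From now on, the constants may depend on $f$, $\rho$, $p$, $\Lambda$ and on the exponents. We first record the size of the cascade: for $0<\sigma\le s$,
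\begin{equation}\label{eq:size}
\sum_k\ba_k\le C\eps\Lg,\qquad c\,\eps^{1-\sigma}\le\|\ba\|_{\dot H^\sigma}\le\sum_k|k|^\sigma\ba_k\le C\eps^{1-\sigma}.
\end{equation}
The first bound follows from Lemma~\ref{lem:cascade}(i). For the last one, use $a_n\le4\eps$ when $2^n\eps\le1$, and $a_n\le C\eps^{-q}2^{-np}$ otherwise. The auxiliary modes contribute at most $C\sum_n2^{\gamma\sigma n}\beta_n\le C\eps^{1-\gamma\sigma}$, because $\gamma\sigma<1$. For the lower bound, take the largest $n$ with $T_n'\le\tau$. Then $a_n\ge\eps/2$ and $|k_n|\ge c/\eps$.

In particular $\ba$ is locally bounded in $H^s$. Since it solves $\dot\ba=X(\ba)$ componentwise, it is a $C^1$ solution in $H^s$.

\subsection{Estimates of commutators}

At time $\tau$ the cascade has reached the frequency $1/\eps$. We measure the errors with the corresponding norm
$$
\|v\|_\tau=\big\|(1+\eps(\tau)^s|k|^s)v_k\big\|_{\ell^2}.
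$$

\begin{proposition}\label{pro:lin}
Let $s<\theta<2$. For every continuous $\Phi:[0,\infty)\to\Pi H^s$ with $\|\Phi(\tau)\|_\tau\le\eps^{\theta+q}$, the equation $\dot\zeta=DX(\ba)\zeta+\Phi$ has a solution $\zeta=\mathcal G\Phi$ in $C^1([0,\infty),\Pi H^s)$ such that
$$
\|\zeta(\tau)\|_\tau\le C\eps^\theta\Lg^q .
$$
The map $\mathcal G$ is $\R$-linear.
\end{proposition}

\begin{proof}
By \eqref{eq:block}, the components outside $\Lambda$ and the components in $\Lambda$ can be treated separately.

\emph{Outside $\Lambda$.} The equation is $\dot\zeta=\mathsf J\zeta+\Phi$, and its propagator $V(\tau,\tau')$ is unitary in $\ell^2$. In each term of $\mathsf J_{kk'}$ we have, since $s\le2$,
$$
\big||k|^s-|k'|^s\big|\le|k^2-k'^2|^{s/2}\le\sum_j|l_j|^s .
$$
By Young's inequality and \eqref{eq:size}, the commutator of $\mathsf J$ with the multiplier $|k|^s$ has norm at most $C\eps^{q-s}\Lg^q$ in $\ell^2$. Duhamel's formula then gives, for $\tau\le\tau'$,
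$$
\|V(\tau,\tau')v\|_{\dot H^s}\le\|v\|_{\dot H^s}+C\eps(\tau')^{-s}\Lg(\tau')^q\|v\|_{\ell^2}
\le C\eps(\tau')^{-s}\Lg(\tau')^q\|v\|_{\tau'} .
$$
Since $\theta>s$, the function $\zeta(\tau)=-\int_\tau^\infty V(\tau,\tau')\Phi(\tau')\dd\tau'$ satisfies the required bound.

\emph{In $\Lambda$.} The real part of $\zeta$ is given by Proposition~\ref{pro:real}(ii). The imaginary part is governed by the matrix $\mathsf J+\mathsf S=-(\mathsf J-\mathsf S)^{\top}$, whose propagator from $\tau'$ to $\tau$ is $\Upsilon(\tau',\tau)^\top$. By Proposition~\ref{pro:real}(i), for $\tau\le\tau'$ this propagator has norm at most $C\eps(\tau)/\eps(\tau')$ in $\ell^1(\Lambda)$. By Proposition~\ref{pro:freq}(ii) and the Cauchy--Schwarz inequality, $\|\Phi\|_{\ell^1(\Lambda)}\le C\Lg\eps^{\theta+q}$. We set
$$
\operatorname{Im}\zeta(\tau)=-\int_\tau^\infty\Upsilon(\tau',\tau)^\top\operatorname{Im}\Phi(\tau')\dd\tau' .
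$$
Then $\|\zeta\|_{\ell^\infty(\Lambda)}\le C\eps^\theta\Lg$.

It remains to insert the weights. There are $O(\Lg)$ frequencies whose level satisfies $2^n\eps(\tau)\le1$, and their weights are bounded. For a frequency $k$ of higher level $n$, we integrate the equation between $\tau$ and the later time $\tau_n=2^{nq}-1$:
$$
|\zeta_k(\tau)|\le|\zeta_k(\tau_n)|+C2^{-nq}\int_0^{\tau_n}\|\zeta\|_{\ell^\infty(\Lambda)}+\int_\tau^\infty|\Phi_k|
\le Cn2^{-n\theta}+\int_\tau^\infty|\Phi_k| .
$$
Since $|k|\le C2^n$ and $\theta>s$, the first term contributes at most $C\eps^\theta\Lg$ to $\|\zeta\|_\tau$. By Minkowski's inequality, the second contributes at most $\eps(\tau)^s\int_\tau^\infty\eps^{\theta+q-s}\le C\eps^\theta$.

The function $\zeta$ is locally bounded in $H^s$ and solves the equation componentwise. Hence it is a $C^1$ solution in $H^s$.
\end{proof}

\subsection{Averaging procedure}

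Let $[v]_\tau=\|v\|_{\ell^1}+\|v\|_\tau$. The weight $W(k)=1+\eps^s|k|^s$ satisfies
$$
W(k+l)\le2\big(W(k)+W(l)\big)\le4W(k)W(l).
$$
The inequalities of Young and Cauchy--Schwarz therefore give, uniformly in $\tau$,
\begin{equation}\label{eq:prod}
\begin{gathered}
{[v]_\tau}\le C\eps^{-1/2}\|v\|_\tau,\qquad [uv]_\tau\le C[u]_\tau[v]_\tau,\\
\|uv\|_\tau\le C\eps^{-1/2}\|u\|_\tau\|v\|_\tau,\qquad\|uv\|_\tau\le C\|Wu\|_{\ell^1}\|v\|_\tau .
\end{gathered}
\end{equation}
By \eqref{eq:size}, $[\ba]_\tau+\|W\ba\|_{\ell^1}\le C\eps\Lg$.

We say that a map, which may depend on parameters, is \emph{of order $j$} if it is the sum of a series $\sum_{i\ge j}\Psi_i(v,\dots,v)$ in which $\Psi_i$ is $i$-linear over $\R$, with norm at most $C^i$ for $[\,\cdot\,]_\tau$. The constant $C$ must not depend on $\tau$ or on the parameters. The operators $U_t$, $\Pi$, $\langle\cdot\rangle$ and the conjugation do not increase $[\,\cdot\,]_\tau$. So the usual calculus of power series in a Banach algebra applies, with uniform constants.

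\emph{Elimination of the zero mode.} Write $g(y)=f(\rho(1+y))-f(\rho)=\kappa y^p+O(y^{p+1})$, where $\kappa\ne0$. For a small $w$ with zero mean, let
$$
\alpha=\big(1-\langle|w|^2\rangle\big)^{1/2},\qquad y=|\alpha+w|^2-1,\qquad
\mu=\alpha^{-1}\operatorname{Re}\langle g(y)(\alpha+w)\rangle .
$$
Assume that $w$ solves
\begin{equation}\label{eq:w}
\ii\partial_tw=-\partial_x^2w+\Pi\big(g(y)(\alpha+w)\big)-\mu w
\end{equation}
and that $\mu$ is integrable on $[0,\infty)$. Then
\begin{equation}\label{eq:psi}
\psi=\sqrt\rho\,\exp\Big(-\ii f(\rho)t+\ii\int_t^\infty\mu\Big)(\alpha+w)
\end{equation}
has mass $\rho$ and solves \eqref{eq:nls}. Indeed, the projection of \eqref{eq:nls} on the nonzero modes is \eqref{eq:w}, and its mean value is $\mu\alpha+\ii\dot\alpha=\langle g(y)(\alpha+w)\rangle$. The real part of this identity is the definition of $\mu$. Its imaginary part follows from \eqref{eq:w}, which gives
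$$
\alpha\dot\alpha=-\operatorname{Re}\langle\bar w\,\partial_tw\rangle=\alpha\operatorname{Im}\langle g(y)w\rangle .
$$
Since $y-(w+\bar w)$ is of order $2$, the nonlinear term of \eqref{eq:w} equals $\kappa\Pi(w+\bar w)^p$ up to a map of order $p+1$.

\emph{Rotating frame.} As $q$ is odd, there is a real $\lambda\neq0$ with $-(-1)^{p/2}\kappa\lambda^q=c_p$. Let $N\ge1$ be an integer, which will serve to adjust the energy. We look for a solution of \eqref{eq:w} of the form
$$
w(t,x)=\ii\lambda\,\big(U_{N^2t}\,z(t)\big)(Nx).
$$
The equation for $z$ is
\begin{equation}\label{eq:z}
\dot z=Y(N^2t,z)+\mathcal R(t,z),
\end{equation}
where $\mathcal R$ is of order $p+1$, with parameters $t$ and $N$.

\emph{Removal of the oscillating terms.} The function $Y(\cdot,v)-X(v)$ is $2\pi$-periodic with zero mean. Hence
$$
G(t,v)=N^{-2}\int_0^{N^2t}\big(Y(t',v)-X(v)\big)\dd t'
$$
is of order $p$. By substitution, $z=v+G(t,v)$ solves \eqref{eq:z} as soon as $v$ is small and
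\begin{equation}\label{eq:v}
\dot v=X(v)+E(t,v),
\end{equation}
where
$$
E=(1+D_vG)^{-1}\big(Y(N^2t,v+G)-Y(N^2t,v)+\mathcal R(t,v+G)-D_vG\,X(v)\big).
$$
The map $E$ is continuous in $(t,v)$. Since $2p-1\ge p+1$, it is of order $p+1$.

\subsection{Proof of Theorem~\ref{thm}}

Let $\eta>0$ be small. We use the slow time $\tau=\eta^qt$ and set $v(t)=\eta\big(\ba(\tau)+\zeta(\tau)\big)$. Equation \eqref{eq:v} becomes $\dot\zeta=DX(\ba)\zeta+\mathcal F(\zeta)$, where
$$
\mathcal F(\zeta)=\big(X(\ba+\zeta)-X(\ba)-DX(\ba)\zeta\big)+\eta^{-p}E\big(\eta^{-q}\tau,\eta(\ba+\zeta)\big).
$$

\emph{Fixed point.} Choose exponents such that
$$
\max(s,3/2)<\theta'<\theta<2,\qquad\theta-\theta'<\theta'-3/2 .
$$
For $\delta\in(0,1]$, let $\mathcal B$ be the set of continuous functions $\zeta:[0,\infty)\to\Pi H^s$ with $\|\zeta\|_*:=\sup_\tau\eps^{-\theta'}\|\zeta(\tau)\|_\tau\le\delta$. It is complete for $\|\cdot\|_*$. For $\zeta\in\mathcal B$ we have $\eps^{-1/2}\|\zeta\|_\tau\le\delta\eps^{\theta'-1/2}\le\eps$. Hence $[\ba+\zeta]_\tau\le C\eps\Lg\le C$, and all the series above converge when $\eta$ is small.

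Since $E$ is of order $p+1=q+2$,
$$
\|\mathcal F(0)\|_\tau\le C\eta(\eps\Lg)^{p+1}\le C\eta\,\eps^{\theta+q}.
$$
Let $\zeta,\tilde\zeta\in\mathcal B$. The bracket in $\mathcal F$ is a sum of time averages of products of $p$ factors, of which at least two come from $\zeta$. In the difference of two such brackets, one factor comes from $\zeta-\tilde\zeta$, and at least one other from $\zeta$ or $\tilde\zeta$. We estimate these products with the second line of \eqref{eq:prod}, and the term with $E$ with the first line. This gives
\begin{align*}
\|\mathcal F(\zeta)-\mathcal F(\tilde\zeta)\|_\tau
&\le C\big(\delta\eps^{\theta'-1/2}(\eps\Lg)^{p-2}+\eta\,\eps^{-1/2}(\eps\Lg)^p\big)\|\zeta-\tilde\zeta\|_\tau\\
&\le C(\delta+\eta)\,\eps^{\theta+q}\,\|\zeta-\tilde\zeta\|_* ,
\end{align*}
by the choice of the exponents. Since $\eps^\theta\Lg^q\le C\eps^{\theta'}$, Proposition~\ref{pro:lin} yields
$$
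\|\mathcal G\mathcal F(0)\|_*\le C\eta,\qquad
\|\mathcal G\mathcal F(\zeta)-\mathcal G\mathcal F(\tilde\zeta)\|_*\le C(\delta+\eta)\|\zeta-\tilde\zeta\|_* .
$$
Fix $\delta$ small, and then $\eta_0$ small. For every $\eta\le\eta_0$ and every $N\ge1$, the map $\mathcal G\mathcal F$ is a contraction of $\mathcal B$. Its fixed point provides a solution $z$ of \eqref{eq:z} on $[0,\infty)$ with
\begin{equation}\label{eq:final}
\|z(t)-\eta\,\ba(\tau)\|_\tau\le C\eta\,\eps^{\theta'},\qquad\|z(t)\|_{\ell^1}\le C\eta\,\eps\Lg .
\end{equation}

\emph{Convergence.} By \eqref{eq:final}, $\|w\|_{L^\infty}\le C\eta\eps\Lg$ and $|\mu|\le C(\eta\eps\Lg)^p$. Hence $\int_t^\infty|\mu|\le C\eta\eps\Lg^p$. Formula \eqref{eq:psi} therefore defines a solution of \eqref{eq:nls} in $C([0,\infty),H^s)$, and this solution satisfies \eqref{eq:conv}. For $0<\sigma\le s$ we have $\|\cdot\|_{\dot H^\sigma}\le\eps^{-\sigma}\|\cdot\|_\tau$, so that
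\begin{equation}\label{eq:norms}
\|\psi(t)\|_{\dot H^\sigma}=\sqrt\rho\,|\lambda|\,\eta N^\sigma\big(\|\ba(\tau)\|_{\dot H^\sigma}+O(\eps^{\theta'-\sigma})\big).
\end{equation}
Since $\theta'>1$, estimate \eqref{eq:rate} follows from \eqref{eq:size}.

\emph{Energy.} The energy of $\psi$ is constant, and $\langle F(|\psi|^2)\rangle$ tends to $F(\rho)$. By \eqref{eq:norms} with $\sigma=1$, the quantity $\|\ba(\tau)\|_{\dot H^1}^2$ has a limit $c_0$, and
$$
\mathcal E(\psi)=F(\rho)+\rho\lambda^2c_0\,\eta^2N^2 .
$$
The number $c_0$ is positive by \eqref{eq:size}, and it depends neither on $\eta$ nor on $N$. Given $e>0$, we take the smallest $N$ for which $\eta=N^{-1}(e/\rho\lambda^2c_0)^{1/2}$ is at most $\eta_0$. When $e$ is small, $N=1$, and the estimates above at $t=0$ give $\|\psi(0)-\sqrt\rho\|_{H^s}\le C\eta\le C\sqrt e$. \qed

\section{Example: condensation into a constant ground state}\label{sec:ex}

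\subsection{The models}

Let $p\ge p_0$ be even, and let $\varphi:\R\to[0,1]$ be smooth and equal to $1$ near $0$. Consider
$$
f(1+y)=\varphi(y)\,y^p+(1-\varphi(y))\,y,\qquad F(r)=\int_1^rf .
$$
The triple $(f,1,p)$ satisfies Assumption~\ref{ass}. The choice $\varphi\equiv1$ gives the equation of Corollary~\ref{cor}. A function $\varphi$ with small support gives the Gross--Pitaevskii nonlinearity $f(r)=r-1$, modified by a uniformly small amount on an arbitrarily short interval of densities. The following proof covers both cases.

\subsection{Proof of Corollary~\ref{cor}}

For $r\ge1$ we have $F(r)\ge0$. For $0\le r\le1$,
$$
F(r)\ge-\frac{(1-r)^{p+1}}{p+1}\ge-\frac4{p+1}(1-\sqrt r)^2 .
$$
Let $\psi\in H^1(\T^d)$ have mass $1$. Then $\langle|\psi|\rangle\ge|\langle\psi\rangle|\ge|\langle\psi\rangle|^2$, and the Poincar\'e inequality gives
$$
\langle(1-|\psi|)^2\rangle=2\big(1-\langle|\psi|\rangle\big)\le2\big(1-|\langle\psi\rangle|^2\big)\le2\langle|\nabla\psi|^2\rangle .
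$$
Hence $\mathcal E(\psi)\ge\frac12\langle|\nabla\psi|^2\rangle$. The minimal energy at mass $1$ is therefore $0$, and it is reached exactly at the constants of modulus $1$.

Given $e>0$, regard the solution of Theorem~\ref{thm} as a function on $\T^d$ that depends on one variable. It has mass $1$ and energy $e$, and it is bounded in $H^1$. Since $f(1)=0$, it tends to $1$ uniformly, hence weakly in $H^1$. On the other hand $\langle|\nabla\psi(t)|^2\rangle$ tends to $e$. So no sequence $\psi(t_n)$ with $t_n\to\infty$ converges in $H^1$. \qed

\section{Conclusion}

We have shown that a conservative Schr\"odinger equation on a compact domain, with a local, polynomial and gauge invariant nonlinearity, can relax to its ground state from any energy level. Along the solutions constructed here, all the mass gathers in the zero mode and all the surplus of energy leaves every bounded range of frequencies. By \eqref{eq:rate}, that energy is located at time $t$ at frequencies of order $t^{1/(p-1)}$. In particular, an orbit that is bounded in the energy space need not be precompact in it.

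The flatness of $f$ is used for three purposes. It keeps the linear frequencies around the constant state integer, it removes the nonlinear frequency shifts of low order, and it leaves room for many auxiliary modes. For the cubic equation on $\T^2$ none of this is available, and relaxation remains an open question there. It is also open whether relaxation can occur for $C^\infty$ data, or for a generic set of data.

\end{document}
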